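# Sparse Personalized PageRank and M-Matrix Complementarity in Time Almost Linear in the Solution Support

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that sparse personalized PageRank, in both its $\ell_1$-regularized and its function-constrained form, can be solved in time almost linear in the volume $N$ of the optimal support. For teleportation parameter $\alpha$ and any fixed $\delta>0$, the time is $\widetilde O(N\min\{N,1/\alpha\}^{\delta})$. It is independent of the size of the graph and polylogarithmic in the accuracy. This is stronger than the accelerated bound, with its factor $1/\sqrt\alpha$, that Fountoulakis and Yang posed as an open problem. The method reduces the problem recursively to linear systems, and its analysis rests on the maximal ergodic lemma. Symmetry is not needed, so we also obtain almost-linear algorithms for local PageRank on directed graphs, for linear complementarity with M-matrices, and for discounted optimal stopping.

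## 1 Introduction

This paper studies the complementarity problem
$$
\text{find } x\in\mathbb R^n:\qquad x\ge0,\qquad Q_\alpha x\ge b,\qquad \langle x,Q_\alpha x-b\rangle=0, \tag{1}
$$
where $Q_\alpha=I-(1-\alpha)W$, $\alpha\in(0,1]$, and $W$ is a nonnegative matrix with column sums at most one. Let $x^*$ be the solution and $S^*$ its support. Let $N$ be $|S^*|$ plus the number of nonzeros in the columns of $W$ indexed by $S^*$. The main example is the optimality system of $\ell_1$-regularized PageRank with penalty $\rho$. There $N\le2/\rho$, however large the graph is.

One family of methods uses cheap local updates. The push method [2] and the proximal gradient method [8] solve the PageRank problem with work $\widetilde O(1/(\rho\alpha))$. Momentum lowers the iteration count but can activate coordinates outside $S^*$, and Fountoulakis and Yang [9] asked whether total work $\widetilde O(1/(\rho\sqrt\alpha))$ is possible. The accelerated bounds in [11, 17] involve quantities that depend on the run, or a higher power of $1/\rho$.

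A second family repeatedly solves the problem on a working set and adds the violated coordinates. This idea goes back to Chandrasekaran [4]. It may need $|S^*|$ rounds, so it costs $\widetilde O(|S^*|N)$ even with fast linear solvers. Martínez-Rubio, Wirth and Pokutta [14] give accelerated and conjugate-direction methods of this type, whose bounds also contain the term $|S^*|N$.

If the whole matrix may be read, Chen, Peng and Wang [5] solve the symmetric Laplacian case in nearly linear time. Vladu [16] treats symmetric M-matrices with $\widetilde O(n^{1/3})$ linear solves.

When $S^*$ is known, problem (1) is a single linear system of size $N$. The extra factors in the local bounds are therefore the price of finding the support. We ask: *can the support be found at essentially the cost of solving one linear system on it?*

**Key intuitions.** Regard the positive part of $b$ as mass and the negative part as capacity that absorbs mass. To enlarge the working set, we call the method recursively with a smaller budget, after placing artificial capacity on the current working set. This capacity limits how much known territory the call can revisit.

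The call may then waste its effort by depositing mass in the artificial capacity. We show that in this case the next linear solve multiplies the iterate by a constant factor on a large set of coordinates. Each coordinate can grow in this way only logarithmically many times.

**Applications in sparsity-constrained optimization.** Lin and Deng [13] minimize a weighted $\ell_1$-norm under a strongly convex constraint, with PageRank as their motivating problem. They prove an $O(1/\sqrt\varepsilon)$ iteration bound. Under a nondegeneracy condition, they also show that the sparsity pattern is identified after finitely many steps. Their analysis does not bound the work by the sparsity of the solution. We obtain such a bound for their PageRank problem.

**Contributions.** First, we give a recursive working-set method (RWS) and a restarted version (rRWS). The latter solves (1) to accuracy $\varepsilon$ in expected time $\mathcal T(N,\alpha)\log(2/\varepsilon)$, where
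$$
\mathcal T(N,\alpha)=N\,\ell^{O(1)}\exp\!\Big(O\big(\sqrt{\log\tau\,\log\ell}\,\big)\Big),\qquad \tau=\min\{N,1/\alpha\},\quad \ell=\log_2\frac{8N}{\alpha}. \tag{2}
$$
For every $\delta\in(0,1]$ we have $\mathcal T\le N\tau^\delta\ell^{O(1/\delta)}$. Moreover, $\mathcal T=N^{1+o(1)}$ whenever $\log(1/\alpha)=N^{o(1)}$.

Second, we apply the method to regularized and constrained PageRank, and identify the support without a nondegeneracy condition. The choice $\delta=1/2$ already gives the bound requested in [9]. We claim no priority for that special case. The contribution is the arbitrarily small exponent, in terms of the actual support and without symmetry.

Third, we derive almost-linear algorithms for local PageRank on directed graphs, local graph partitioning, M-matrix complementarity and optimal stopping.

**Outline.** Section 2 fixes notation and basic facts. Sections 3 and 4 present RWS and rRWS. Section 5 treats sparse PageRank, Section 6 gives further applications, and Section 7 concludes. The proofs are in the appendix.

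## 2 Preliminaries

Inequalities and minima between vectors are coordinatewise. We write $r=r_+-r_-$ for the positive and negative parts of $r$, and $r_S$ for $r$ with its entries outside $S$ set to zero. Let $\omega_v$ be one plus the number of nonzeros in column $v$ of $W$, and put $\operatorname{size}(S)=\sum_{v\in S}\omega_v$. Thus $N=\operatorname{size}(S^*)$.

If $b\le0$ then $x^*=0$, and we ignore this case in the time bounds. Time is counted in arithmetic operations, and $\widetilde O$ hides polylogarithmic factors. We drop the subscript of $Q_\alpha$ when it is clear.

**Assumption 1 (local access).** The indices with $b_v>0$ are given as a list. For any $v$, the numbers $b_v$ and $\omega_v$ can be read in time $O(1)$, and column $v$ of $W$ in time $O(\omega_v)$.

**Definition 1.** The *residual* of $x$ is $r=b-Q_\alpha x$. A vector $x\ge0$ is a *subsolution for $(\alpha,b)$* if $r\ge0$ on $\operatorname{supp}x$. Its *excess* is $\|r_+\|_1$, and its *working set* is
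$$A_{\alpha,b}(x)=\{v:\ b_v+(1-\alpha)(Wx)_v>0\}=\operatorname{supp}x\cup\operatorname{supp}r_+ .$$

Zero is always a subsolution. The residual of a subsolution is nonnegative on the working set and nonpositive elsewhere.

The next proposition collects monotonicity facts familiar from complementarity theory [7] and the divisible sandpile [12]. Its proof is in Appendix C.1.

**Proposition 1.** Problem (1) has a unique solution. Let $x$ be a subsolution for $(\alpha,b)$ with residual $r$.

1. We have $x\le x^*$, $A_{\alpha,b}(x)\subseteq S^*$ and $\alpha\|x^*-x\|_1\le\|r_+\|_1$.
2. We have $Qx\le b_+$ and $\alpha\|x\|_1\le\|b_+\|_1$.
3. Let $y$ be a subsolution for $(\alpha,r)$. Then $x+y$ is a subsolution for $(\alpha,b)$, and its working set contains $A_{\alpha,b}(x)\cup A_{\alpha,r}(y)$. The vector $\nu=r_+-Qy$ is nonnegative, and the excess of $x+y$ equals
$$\|r_+\|_1-\mathbf 1^\top Qy-\|\min\{\nu,r_-\}\|_1\ \le\ \|r_+\|_1. \tag{3}$$

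For a set $S$, let $G_S$ be the inverse of the principal submatrix $Q_{SS}$, padded with zeros. The Neumann series shows that $G_S\ge0$ and that
$$a_S\le G_Sa,\qquad \|G_Sa\|_1\le\|a\|_1/\alpha\qquad\text{for all }a\ge0. \tag{4}$$

Linear systems are solved only approximately, using the known solver stated in Lemma 1 of Appendix B. The following routine keeps the subsolution property exact. It is analysed in Appendix C.2.

**Proposition 2.** Let $S\ne\emptyset$, let $r\ge0$ on $S$, and let $\eta>0$. A routine $\mathrm{Sweep}(\alpha,S,r,\eta)$ returns a subsolution $z$ for $(\alpha,r)$ with
$$\operatorname{supp}z\subseteq S,\qquad z\ge G_Sr-\eta\mathbf 1 .$$
It solves one system in $Q_{SS}$, and its expected time is $\operatorname{size}(S)$ times a polylogarithm of $\operatorname{size}(S)(1+\|r_S\|_1/\eta)/\alpha$.

## 3 A working-set method with recursive exploration

Algorithm 1 receives a budget $B>0$. It either halves the excess or finds a working set of size at least $B$. A real parameter $k\ge2$ is shared by all levels of the recursion.

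> **Algorithm 1.** $\mathrm{RWS}(\alpha,b,B)$
>
> Throughout, $r=b-Q_\alpha x$ and $A=A_{\alpha,b}(x)$ refer to the current $x$.
>
> 1. Set $x\leftarrow0$, $m\leftarrow\|b_+\|_1$, $\sigma\leftarrow 2km/B$, $\eta\leftarrow m/(64B)$.
> 2. **If** $\alpha=1$ and $\operatorname{size}(A)<B$, **return** $b_+$.
> 3. **While** $\|r_+\|_1>m/2$ and $\operatorname{size}(A)<B$, perform the following *round*:
>    - $y\leftarrow \mathrm{RWS}\big(\min\{1,k\alpha\},\ r-\sigma\omega_A,\ B/k\big)$
>    - $S\leftarrow A\cup\operatorname{supp}y$
>    - $z\leftarrow\mathrm{Sweep}(\alpha,S,\ r-Q_\alpha y,\ \eta)$
>    - $x\leftarrow x+y+z$
> 4. **Return** $x$.

The term $\sigma\omega_A$ is the artificial capacity. In PageRank terms, the inner problem has a larger teleportation parameter and a larger $\ell_1$-penalty on the coordinates already found.

The central estimate is that the number of rounds is only logarithmic in $B$ and $1/\alpha$. The next two results are proved in Appendix D.

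**Theorem 1.** $\mathrm{RWS}(\alpha,b,B)$ returns a subsolution $x$ for $(\alpha,b)$ with $\operatorname{size}(\operatorname{supp}x)\le2B$, such that
$$\|(b-Q_\alpha x)_+\|_1\le\tfrac12\|b_+\|_1\qquad\text{or}\qquad \operatorname{size}(A_{\alpha,b}(x))\ge B .$$
It performs no round if $B\le1$ or $\alpha=1$. Otherwise it performs at most $C_0k\log_2(4B/\alpha)$ rounds, not counting those of inner calls, where $C_0\ge1$ is an absolute constant. Every round has $\operatorname{size}(S)\le2B$.

**Corollary 1.** Let $B\ge1$ and let $h\ge1$ be an integer. Put
$$\tau_B=\min\{B,1/\alpha\},\qquad \ell_B=\log_2(4B/\alpha),\qquad k=\max\{2,\tau_B^{1/h}\}. \tag{5}$$
The sets passed to Sweep in the entire recursion have total size at most
$$8B\,\tau_B^{1/h}(C_0\ell_B)^h .$$
Apart from reading the positive entries of $b$, the expected time is at most $h\,\ell_B^{O(1)}$ times this quantity.

## 4 RWS with a restart scheme

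Restarting gives high accuracy, and doubling the budget removes the need to know $N$.

> **Algorithm 2.** $\mathrm{rRWS}(\alpha,b,\varepsilon)$
>
> 1. Set $x\leftarrow0$ and $B\leftarrow1$.
> 2. **While** the excess of $x$ is larger than $\varepsilon\|b_+\|_1$:
>    - Set $h\leftarrow\max\{1,\lceil\sqrt{\log\tau_B/\log\ell_B}\,\rceil\}$ and choose $k$ by (5).
>    - $x\leftarrow x+\mathrm{RWS}(\alpha,\ b-Q_\alpha x,\ B)$
>    - If this step did not halve the excess, set $B\leftarrow2B$.
> 3. **Return** $x$.

Our main result follows. Its proof is in Appendix E.

**Theorem 2.** Suppose Assumption 1 holds and $\varepsilon\in(0,1)$. Then rRWS returns a subsolution $x$ with excess at most $\varepsilon\|b_+\|_1$. In particular,
$$0\le x\le x^*,\qquad \alpha\|x^*-x\|_1\le\varepsilon\|b_+\|_1 .$$
It reads only columns of $W$ indexed by $S^*$, and its expected time is at most $\mathcal T(N,\alpha)\log(2/\varepsilon)$.

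**Remark 1.** The reduction to linear systems is deterministic. Randomness enters only through the linear solver, and the guarantees on the output hold with certainty.

**Remark 2.** The exponent of $N$ is optimal. If the columns have boundedly many nonzeros and $\varepsilon$ is small, the output alone has $\Omega(N)$ nonzero entries.

## 5 Active-set identification in sparse PageRank

Consider a connected, undirected, unweighted graph with degree vector $d\ge\mathbf 1$ and $D=\operatorname{diag}(d)$. Let $W$ be its column-stochastic random-walk matrix, and let $s$ be the indicator of a seed vertex. For $\beta\in(0,1)$, define
$$g(u)=\tfrac12\langle u,Hu\rangle-\beta\langle s,D^{-1/2}u\rangle,\qquad H=\tfrac{1+\beta}2I-\tfrac{1-\beta}2D^{-1/2}WD^{1/2}.$$
The matrix $H$ is symmetric, with $\beta I\preceq H\preceq I$. The regularized problem of [8, 9] and the constrained problem of [13] are
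$$\min_u\ F_\rho(u):=g(u)+\rho\beta\|D^{1/2}u\|_1, \tag{6}$$
$$\min_u\ \|D^{1/2}u\|_1\quad\text{s.t.}\quad g(u)\le\theta. \tag{7}$$
As in [13], we assume that (7) is strictly feasible and that zero is infeasible. Equivalently, $\min g<\theta<0$.

Set $\alpha=2\beta/(1+\beta)$, so that $\beta\le\alpha\le2\beta$. The following two results are proved in Appendix F.

**Proposition 3.** For $\rho>0$, let $x_\rho$ solve (1) with $b=s-\rho d$. Then $u_\rho=\alpha D^{-1/2}x_\rho$ is the minimizer of (6), and $\operatorname{size}(\operatorname{supp}u_\rho)\le2/\rho$. The solution of (7) is $u^*=u_{\rho^*}$ for some $\rho^*\in(0,1)$, and $g(u^*)=\theta$.

**Theorem 3.** Let $\varepsilon\in(0,1)$.

1. Let $N=\operatorname{size}(\operatorname{supp}u_\rho)$. In expected time $\mathcal T(N,\alpha)\log(2/\varepsilon)$, one can compute $u$ with
$$0\le u\le u_\rho,\qquad \|D^{1/2}(u_\rho-u)\|_1\le\varepsilon,\qquad F_\rho(u)-F_\rho(u_\rho)\le\varepsilon^2/2 .$$
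2. Let $N=\operatorname{size}(\operatorname{supp}u^*)$. In expected time $\mathcal T(N,\alpha)\log^2(2/\varepsilon)$, without knowing $N$ or $\rho^*$, one can compute $u$ with
$$0\le u\le u^*,\qquad g(u)\le\theta+\varepsilon,\qquad \|u-u^*\|_2^2\le2\varepsilon/\beta .$$
In particular, $\|D^{1/2}u\|_1\le\|D^{1/2}u^*\|_1$.

**Remark 3.** At every accuracy, each zero of the solution is a zero of the output. In part 2, the two supports coincide once $\varepsilon<\frac\beta2\min\{(u_v^*)^2:u_v^*>0\}$. Strict complementarity is not required.

## 6 Further applications

The results of this section are proved in Appendix G. Write $\operatorname{pr}(s)=\alpha Q_\alpha^{-1}s$ for the PageRank vector of $s$. We first obtain the guarantee of the push method, whose classical cost is $O(1/(\rho\alpha))$ [2].

**Corollary 2.** Consider a directed unweighted graph with out-degrees $d\ge\mathbf 1$ and random-walk matrix $W$. Given a seed indicator $s$ and $\rho\in(0,1)$, one can compute $p\ge0$ and $q$ with
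$$p=\operatorname{pr}(s-q),\qquad 0\le q\le\rho d,$$
in expected time $\mathcal T(4/\rho,\alpha)$.

For a vertex set $Z$ in an undirected unweighted graph, let $\operatorname{vol}(Z)$ be its total degree and $\partial Z$ its edge boundary.

**Corollary 3.** Let $V$ and $\phi\in[1/V,1/16]$ be given. Suppose a set $Z$ has $\operatorname{vol}(Z)\le V$ and $|\partial Z|\le\phi\operatorname{vol}(Z)$. Then from any seed in a subset of $Z$ carrying at least half its volume, one can find a nonempty set $L$ with
$$\operatorname{vol}(L)\le4V,\qquad |\partial L|\le16\sqrt{\phi\log(4V)}\,\operatorname{vol}(L),$$
in expected time $V^{1+o(1)}$.

Cut guarantees of this kind are known with time $\widetilde O(V/\phi)$ [2] and $\widetilde O(V/\sqrt\phi)$ [3]. Corollary 3 removes the polynomial dependence on $1/\phi$.

Finally, the column-sum condition can be dropped if the whole matrix is available.

**Corollary 4.** Let $P\ge0$ have spectral radius below one, and let $M=I-P$ have $E$ nonzeros. Suppose we know an upper bound $\kappa$ on the column sums of $M^{-1}$. Then the solution of
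$$x\ge0,\qquad Mx\ge b,\qquad \langle x,Mx-b\rangle=0$$
can be computed to $\ell_1$-error $\varepsilon\|b_+\|_1$ in expected time $\mathcal T(E,1/(3\kappa))\log(2/\varepsilon)$.

**Remark 4.** Take any Markov chain on $n$ states with row-stochastic matrix $\Pi$, discount $\gamma<1$, stopping reward $f$ and running reward $c$. The optimal stopping value satisfies $J=\max\{f,\ c+\gamma\Pi J\}$. Hence $J-f$ solves the problem of Corollary 4 with $P=\gamma\Pi$, $b=c-Mf$ and $\kappa=n/(1-\gamma)$. The time is $E^{1+o(1)}$ whenever $\log\frac1{(1-\gamma)\varepsilon}=E^{o(1)}$.

## 7 Conclusion

For problem (1), finding the support costs only a subpolynomial factor more than solving a linear system on it. As a result, sparse PageRank needs polynomial dependence on neither the teleportation parameter nor the accuracy. It remains open whether the overhead in (2) can be made polylogarithmic, and whether the argument extends to nonlinear diffusions.

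# Appendix

**Structure of the appendix.** Appendix A records limitations, and Appendix B states two known tools. Appendices C through G contain the proofs for Sections 2 through 6, in that order.

## A Limitations

The method depends on the sign pattern of $Q$. It does not improve the bound of [13] for general strongly convex constraints. We count arithmetic operations rather than bit operations, do not optimize constants, and report no experiments. For symmetric Laplacian problems in which $N$ is comparable to the size of the whole graph, the algorithm of [5] is faster than ours by a subpolynomial factor.

## B Auxiliary lemmas

The first lemma is the only substantial result that we use without proof. It is the M-matrix solver of [1], based on the directed Laplacian solver of [6]. For undirected graphs, the solver of [15] can be used instead.

**Lemma 1.** Let $P\ge0$ have spectral radius below one, and let $M=I-P$ have $E$ nonzeros. Let $K$ be a known upper bound on the row and column sums of $M^{-1}$. Given a vector $f$ and $\zeta\in(0,1)$, a randomized algorithm runs in time $O(E\log^{O(1)}(2EK/\zeta))$ and, with probability at least $1/2$, returns $z$ with $\|Mz-f\|_2\le\zeta\|f\|_2$.

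We check the residual and repeat on failure. The answer is then always correct, and the time bound holds in expectation.

The second lemma is a form of Hopf's maximal ergodic lemma. The proof follows Garsia [10].

**Lemma 2.** Let $f,a\ge0$, let $t>0$, and put $U=\{v\in S:(G_Sf)_v>t(G_Sa)_v\}$. Then $\|a_U\|_1\le\|f\|_1/t$.

*Proof.* Let $w=G_S(f-ta)$, so that $U=\operatorname{supp}w_+$. For $v\in U$,
$$w_v=f_v-ta_v+(1-\alpha)(Ww)_v\le f_v-ta_v+(Ww_+)_v .$$
Summing over $U$ and using the column sums of $W$ gives
$$\|w_+\|_1\le\|f\|_1-t\|a_U\|_1+\|w_+\|_1 .\qquad\square$$

## C Proof details in Section 2

For $y\ge0$, the definition of $Q_\alpha$ gives
$$y_v=0\ \Longrightarrow\ (Q_\alpha y)_v\le0,\qquad\qquad \mathbf 1^\top Q_\alpha y\ge\alpha\|y\|_1. \tag{8}$$
If $\alpha'=\min\{1,k\alpha\}$ and $y\ge0$, then also
$$Q_{\alpha'}y\ge Q_\alpha y,\qquad\qquad \mathbf 1^\top Q_{\alpha'}y\le k\,\mathbf 1^\top Q_\alpha y. \tag{9}$$
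For the last inequality, note that a column of $W$ with sum $t\le1$ gives a column of $Q_\alpha$ with sum $(1-t)+\alpha t$.

### C.1 Proof of Proposition 1

The solutions of (1) are the fixed points of $T(x)=(b+(1-\alpha)Wx)_+$. This map is monotone and contracts the $\ell_1$-norm by the factor $1-\alpha$. Hence $x^*$ exists and is unique.

*Part 1.* A subsolution satisfies $T(x)=(x+r)_+=x+r_+\ge x$. Iterating $T$ gives $x\le x+r_+\le x^*$, which proves the first two claims. The third follows from
$$\|x^*-x\|_1\le\|T(x^*)-T(x)\|_1+\|r_+\|_1\le(1-\alpha)\|x^*-x\|_1+\|r_+\|_1 .$$

*Part 2.* On $\operatorname{supp}x$ we have $Qx\le b$, and elsewhere $Qx\le0$ by (8). Thus $Qx\le b_+$. Summing the coordinates and using (8) gives the norm bound.

*Part 3.* The residual of $x+y$ is $r-Qy$. It is nonnegative on $\operatorname{supp}y$ by assumption. It is nonnegative on $\operatorname{supp}x\setminus\operatorname{supp}y$ because $r\ge0$ and $Qy\le0$ there. So $x+y$ is a subsolution.

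The inclusion of working sets follows from $Wy\ge0$ and $b+(1-\alpha)Wx=x+r\ge r$.

Part 2, applied to $y$, gives $\nu\ge0$. Finally,
$$(r-Qy)_+=(\nu-r_-)_+=\nu-\min\{\nu,r_-\}.$$
Summing the coordinates and using (8) gives (3). $\square$

### C.2 Proof of Proposition 2

Put $\xi=\alpha\eta/(2|S|)$. By (4), the row and column sums of $G_S$ are at most $|S|/\alpha$. Apply Lemma 1 to $Q_{SS}$, with right-hand side the restriction of $r-\xi\mathbf 1$ to $S$, and with $\zeta=\xi/(\|r_S\|_1+2\xi|S|)$. This gives $\tilde z$ supported on $S$ with
$$r_v-2\xi\le(Q\tilde z)_v\le r_v\qquad(v\in S).$$
Return $z=\tilde z_+$.

If $z_v>0$, then $z_v=\tilde z_v$ and $Wz\ge W\tilde z$, so $(Qz)_v\le(Q\tilde z)_v\le r_v$. Hence $z$ is a subsolution for $(\alpha,r)$. Since $G_S\ge0$,
$$z\ge\tilde z=G_SQ\tilde z\ge G_Sr-2\xi G_S\mathbf 1\ge G_Sr-\eta\mathbf 1 .\qquad\square$$

## D Convergence analysis of RWS

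### D.1 Proof of Theorem 1

If $m=0$, the output is zero and there is nothing to prove. If $m>0$ and $B\le1$, then $\operatorname{size}(A)\ge1\ge B$ at the start, and the output is again zero. If $\alpha=1$, then either $\operatorname{size}(A)\ge B$ at the start, or the output is the exact solution $b_+$, whose support has size less than $B$.

In the remaining cases we use induction on $\lceil\log_kB\rceil$. We may therefore apply the theorem to the inner calls.

**Part 1: invariants.** Consider a round that starts from a subsolution $x$ with excess at most $m$. Write
$$e=r_+,\qquad c=r_-,\qquad \alpha'=\min\{1,k\alpha\},\qquad Q'=Q_{\alpha'},\qquad b'=r-\sigma\omega_A .$$
Then $c$ vanishes on $A$, and $m/2<\|e\|_1\le m$.

The inner call returns a subsolution $y$ for $(\alpha',b')$, with residual $r'=b'-Q'y$. By (9), $r-Qy\ge r'$. Hence $y$ is also a subsolution for $(\alpha,r)$.

The vector $r-Qy$ is nonnegative on $\operatorname{supp}y$. It is nonnegative on $A\setminus\operatorname{supp}y$ by (8). So the call to Sweep is valid.

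Apply Proposition 1(3) twice. It shows that $x+y+z$ is a subsolution, that the excess does not increase, and that the working set does not shrink. The support of $x+y+z$ lies in $S$, and
$$\operatorname{size}(S)<B+2B/k\le2B .$$
The two alternatives in the theorem are the stopping conditions of the loop. It remains to count the rounds.

**Part 2: mass balance.** Define
$$\nu'=e-Q'y,\qquad \nu=e-Qy,\qquad a=\min\{\nu',\sigma\omega_A\}.$$
Proposition 1(2) gives $Q'y\le b'_+\le e$. Together with (8) and (9), this yields
$$0\le a\le\nu'\le\nu,\qquad \|\nu'\|_1\le m .$$
The vector $a$ is the mass held in the artificial capacity.

We have $r'=\nu'-c-\sigma\omega_A$, and the vectors $c$ and $\omega_A$ have disjoint supports. Therefore $\nu'=r'_++\min\{\nu',c\}+a$. Summing the coordinates gives
$$\|e\|_1=\|r'_+\|_1+\|a\|_1+\mathbf 1^\top Q'y+\|\min\{\nu',c\}\|_1. \tag{10}$$

Let $A'=A_{\alpha',b'}(y)$. By induction, either $\operatorname{size}(A')\ge B/k$ or $\|r'_+\|_1\le\|b'_+\|_1/2\le\|e\|_1/2$. Every round thus belongs to at least one of the three cases below.

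**Part 3: counting rounds.**

*Case 1: $\operatorname{size}(A')\ge B/k$.* On $A'\cap A$ we have $r'\ge0$, and hence $\nu'\ge\sigma\omega$. It follows that
$$\operatorname{size}(A'\cap A)\le m/\sigma=B/(2k).$$
Since $b'\le r$ and $\alpha'\ge\alpha$, we have $A'\subseteq A_{\alpha,r}(y)$. By Proposition 1(3), the new working set contains $A\cup A'$. Its size has grown by at least $B/(2k)$. The loop stops when the size reaches $B$, so there are at most $2k+1$ such rounds.

*Case 2: $\|r'_+\|_1\le\|e\|_1/2$ and $\|a\|_1<\|e\|_1/4$.* By (3), (9) and (10), adding $y$ lowers the excess by
$$\mathbf 1^\top Qy+\|\min\{\nu,c\}\|_1\ \ge\ \frac1k\Big(\mathbf 1^\top Q'y+\|\min\{\nu',c\}\|_1\Big)\ \ge\ \frac{\|e\|_1}{4k}\ \ge\ \frac m{8k}.$$
The loop stops when the excess reaches $m/2$, so there are at most $4k+1$ such rounds.

*Case 3: $\|a\|_1\ge\|e\|_1/4$.* Here $\|a\|_1\ge m/8$. On $A$ we have $r-Qy=\nu\ge a$. On $S\setminus A$ we have $r-Qy\ge0=a$. Proposition 2 therefore gives
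$$z\ge G_Sa-\eta\mathbf 1. \tag{11}$$
Since $\operatorname{supp}x\subseteq S$, Proposition 1(2) gives
$$x=G_SQx\le G_Sb_+. \tag{12}$$

Call a vertex $v\in A$ *good* if
$$(G_Sb_+)_v\le32\,(G_Sa)_v\qquad\text{and}\qquad a_v\ge2\eta .$$
By Lemma 2, the vertices that violate the first condition carry $a$-mass at most $m/32$. Since $|A|<B$, those that violate the second carry $a$-mass at most $2\eta B=m/32$. The good vertices thus carry $a$-mass at least $m/16$. As $a\le\sigma\omega$, they form a set of size at least
$$\frac m{16\sigma}=\frac B{32k}.$$

For a good $v$, (4) gives $(G_Sa)_v\ge2\eta$. Then (11) and (12) imply
$$z_v\ge\tfrac12(G_Sa)_v\ge\max\{\eta,\ x_v/64\}\ge(x_v+\eta)/65 .$$

Now consider the potential
$$\Phi(x)=\sum_v\omega_v\log(1+x_v/\eta).$$
It starts at zero and never decreases. Since $\log(1+1/65)\ge1/66$, each round in Case 3 raises it by at least $B/(2112k)$.

Every iterate has support of size at most $2B$, and satisfies $x_v\le m/\alpha$ by Proposition 1(2). Hence $\Phi\le2B\log(1+64B/\alpha)$ throughout. There are therefore at most $4224\,k\log(1+64B/\alpha)$ rounds in Case 3.

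Adding the three counts proves the theorem. $\square$

### D.2 Proof of Corollary 1

A call at depth $i$ has parameter $\min\{1,k^i\alpha\}$ and budget $B/k^i$. Since $k^h\ge\tau_B$, calls at depth $h$ perform no rounds.

By Theorem 1, there are at most $(C_0k\ell_B)^{i+1}$ rounds at depth $i$, and each uses a set of size at most $2B/k^i$. The total size is at most
$$2Bk\sum_{i=0}^{h-1}(C_0\ell_B)^{i+1}\le4Bk(C_0\ell_B)^h\le8B\tau_B^{1/h}(C_0\ell_B)^h .$$

We now bound the cost of one round in a call with budget $B'\le B$. The right-hand side given to Sweep has $\ell_1$-norm at most $m=64B'\eta$ on $S$. By Proposition 2, Sweep takes expected time $B'\ell_B^{O(1)}$.

Each call stores its iterate $x$, the vector $Qx$ and its working set in balanced search trees. If the call performs a round, the positive part of its right-hand side has fewer than $B'$ entries. The support of $x$ has size at most $2B'$, so all these trees have $O(B')$ entries. Computing the size of the working set requires only the numbers $\omega_v$, and not the columns.

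The vector $b'=r-\sigma\omega_A$ is never written out. Its positive entries lie in $A$, and the parent lists them. Any other entry is evaluated on demand through the at most $h$ ancestors of the inner call. We charge steps 1 and 2 of an inner call to the round that creates it.

The bookkeeping per round is thus $O(B'h\ell_B)$. Summing over the rounds as above gives the time bound. $\square$

## E Convergence analysis of rRWS

*Proof of Theorem 2.* By Theorem 1 and Proposition 1(3), every iterate is a subsolution and the excess never increases. The error bounds follow from Proposition 1(1).

If a step does not halve the excess, Theorem 1 and Proposition 1(3) show that the new working set has size at least $B$. That set lies in $S^*$, so $B\le N$ before the doubling. Hence $B\le2N$ throughout, and there are at most $\log_2(2N)+\lceil\log_2(1/\varepsilon)\rceil$ steps.

Our choice of $h$ gives
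$$\tau_B^{1/h}(C_0\ell_B)^h\le\ell_B^{O(1)}\exp\!\Big(O\big(\sqrt{\log\tau_B\,\log\ell_B}\,\big)\Big),$$
where $\tau_B\le2\tau$, $\ell_B\le\ell$ and $h=O(\ell)$. The outer vectors $x$, $Qx$ and $(b-Qx)_+$ each have at most $N$ nonzeros. Maintaining them costs $O(N\ell)$ per step, and a lookup costs $O(\ell)$. Corollary 1 now gives the time bound.

It remains to check which columns are read. Let $x$ be a subsolution for $(\alpha,b)$ with residual $r$, and let $\alpha'\ge\alpha$ and $b'\le r$. The exact solution $y^*$ for $(\alpha',b')$ is a subsolution for $(\alpha,r)$. By Proposition 1, $x+y^*\le x^*$.

By induction on the depth, the solution of every inner problem is supported in $S^*$. So are all working sets. Columns are read only for members of working sets. $\square$

## F Proof details for sparsity identification

### F.1 Proof of Proposition 3

We have $H=\frac{1+\beta}2D^{-1/2}Q_\alpha D^{1/2}$. For $u=\alpha D^{-1/2}x$, this gives
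$$\nabla g(u)=\beta D^{-1/2}(Qx-s). \tag{13}$$

Let $q=s-Qx_\rho$. By (1) and Proposition 1(2), we have $0\le q\le\rho d$, with $q=\rho d$ on $\operatorname{supp}x_\rho$. In view of (13), these relations imply the optimality conditions of the strongly convex problem (6). Moreover, $\|q\|_1\le1$ by (8), and $\omega\le2d$. This gives the size bound.

By Slater's condition, a solution $u^*$ of (7) has a multiplier $\lambda\ge0$. If $\lambda=0$, then $u^*=0$, which is infeasible. Hence $\lambda>0$, $g(u^*)=\theta$, and $u^*=u_{\rho^*}$ with $\rho^*=1/(\beta\lambda)$. Since $u_\rho=0$ for $\rho\ge1$, we have $\rho^*<1$. $\square$

### F.2 Proof of Theorem 3

*Part 1.* Run $\mathrm{rRWS}(\alpha,s-\rho d,\varepsilon)$ and set $u=\alpha D^{-1/2}x$. Theorem 2 gives the first two claims, because $\|(s-\rho d)_+\|_1\le1$.

On the nonnegative orthant, $F_\rho$ agrees with a quadratic whose gradient at $u_\rho$ vanishes on $\operatorname{supp}u_\rho$. Therefore
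$$F_\rho(u)-F_\rho(u_\rho)=\tfrac12\langle u-u_\rho,H(u-u_\rho)\rangle\le\varepsilon^2/2 .$$

*Part 2.* If $\theta+\varepsilon\ge0$, the point $u=0$ satisfies the first two claims. Assume now that $\theta+\varepsilon<0$.

Put $\tilde g(x)=g(\alpha D^{-1/2}x)$ and $\Gamma(\rho)=\tilde g(x_\rho)$. Every subsolution for $(\alpha,s-\rho d)$ lies in the convex set $\{x\ge0:Qx\le s\}$. On this set, $s-Qx$ is nonnegative with sum at most one. By (13), the entries of $\nabla\tilde g$ then lie in $[-\alpha,0]$. Thus, for $x\le x'$ in this set,
$$0\le\tilde g(x)-\tilde g(x')\le\alpha\|x'-x\|_1. \tag{14}$$

For $\rho\le\rho'$, the vector $x_{\rho'}$ is a subsolution for $(\alpha,s-\rho d)$, with residual at most $(\rho'-\rho)d$. Hence $x_{\rho'}\le x_\rho$, and $\Gamma$ is nondecreasing.

If also $\rho\ge\rho^*$, the positive part of that residual is supported in $\operatorname{supp}u^*$. The excess is then at most $(\rho'-\rho)N$. By Proposition 1(1) and (14), $\Gamma$ is $N$-Lipschitz on $[\rho^*,1]$. Since $\Gamma(\rho^*)=\theta$ and $\Gamma(1)=0$, the interval
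$$\mathcal I=\{\rho:\ \theta+\varepsilon/4<\Gamma(\rho)\le\theta+3\varepsilon/4\}\subset(\rho^*,1)$$
has length at least $\varepsilon/(2N)$.

For $\bar N=1,2,4,\dots$, perform $\lceil\log_2(4\bar N/\varepsilon)\rceil$ bisection steps, starting from the bracket $[0,1]$. At the midpoint $\rho$, run $\mathrm{rRWS}(\alpha,s-\rho d,\varepsilon/4)$. Abort the run as soon as the working set of its outer iterate has size greater than $\bar N$. Then proceed as follows.

- If the run was aborted, or its output satisfies $\tilde g(x)\le\theta+\varepsilon/4$, keep the upper half of the bracket.
- If $\tilde g(x)>\theta+\varepsilon$, keep the lower half.
- Otherwise, return $u=\alpha D^{-1/2}x$.

By (14), a completed run satisfies
$$\Gamma(\rho)\le\tilde g(x)\le\Gamma(\rho)+\varepsilon/4. \tag{15}$$
A returned point therefore has $\Gamma(\rho)>\theta$, and so $\rho>\rho^*$. It follows that $0\le u\le u_\rho\le u^*$. The bound $g(u)\le\theta+\varepsilon$ holds by construction.

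Suppose $\bar N\ge N$. An abort then implies $\rho<\rho^*$. Together with (15), this shows that the bracket always contains $\mathcal I$. After the allotted steps the bracket would be shorter than $\mathcal I$, so a point must be returned. Hence $\bar N<2N$ throughout.

Each run has $B\le2\bar N$, and the argument of Appendix E bounds its expected time by $\mathcal T(\bar N,\alpha)\log(8/\varepsilon)$. Summing over the runs gives the stated time.

Finally, $\nabla g(u^*)\le0$ and $u\le u^*$. Strong convexity gives
$$\varepsilon\ge g(u)-g(u^*)\ge\tfrac\beta2\|u-u^*\|_2^2 .\qquad\square$$

## G Proof details in Section 6

### G.1 Proof of Corollary 2

Run $\mathrm{rRWS}(\alpha,s-\rho d/2,\rho/2)$, and set $p=\alpha x$ and $q=s-Qx$. Then $p=\operatorname{pr}(s-q)$, and $q\ge0$ by Proposition 1(2). The excess is at most $\rho/2$, so
$$q\le\rho d/2+(\rho/2)\mathbf 1\le\rho d .$$
The size bound in Appendix F.1 does not use symmetry, and here it gives $N\le4/\rho$. $\square$

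### G.2 Proof of Corollary 3

We use a version of the sweep-cut argument of [2]. Take $\alpha=8\phi$ and $\rho=1/(4V)$.

A walk started from the degree distribution on $Z$ always has law at most $d/\operatorname{vol}(Z)$. It therefore leaves $Z$ at any given step with probability at most $\phi$. The PageRank vector of this distribution has mass at most $\phi/\alpha=1/8$ outside $Z$. By Markov's inequality, seeds carrying at least half the volume of $Z$ satisfy $\|\operatorname{pr}(s)_Z\|_1\ge3/4$.

For such a seed, compute $p$ by Corollary 2. Since $\operatorname{pr}(q)\le\rho d$, we have $\|p_Z\|_1\ge1/2$. Also $\|p\|_1\le1$.

Let $\psi=D^{-1}p$, and let $L_t=\{i:\psi_i>t\}$ for $t\in[\rho,1]$. Then $\operatorname{vol}(L_t)\le4V$, and
$$\int_\rho^1\operatorname{vol}(L_t)\,dt=\sum_id_i(\psi_i-\rho)_+\ge\tfrac12-\rho V=\tfrac14. \tag{16}$$
Summing the inequality $Qp\le\alpha s$ over $L_t$ gives
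$$\sum_{\text{edges }ij:\ \psi_i>t\ge\psi_j}(\psi_i-\psi_j)\le\frac\alpha{1-\alpha}\le2\alpha. \tag{17}$$

Put $w=\max\{\psi,\rho\mathbf 1\}$. The sums below run over edges $ij$ with $w_i>w_j$. Integrating (17) against $dt/t$ over $[\rho,1]$ yields
$$\sum\frac{(w_i-w_j)^2}{w_i}\le\sum(\psi_i-\psi_j)\log\frac{w_i}{w_j}\le2\alpha\log(4V).$$
We also have $\sum w_i\le\|p\|_1\le1$. By the Cauchy–Schwarz inequality,
$$\int_\rho^1|\partial L_t|\,dt=\sum(w_i-w_j)\le4\sqrt{\phi\log(4V)} .$$
Comparing this with (16) gives a nonempty level set with the required ratio. It is found by sorting the support of $\psi$. The time is $V^{1+o(1)}$ because $1/\alpha\le V$. $\square$

### G.3 Proof of Corollary 4

Apply Lemma 1 to $M^\top$, with $K=n\kappa$, to find $w$ with $\frac12\mathbf 1\le M^\top w\le\frac32\mathbf 1$. Since $M^{-1}\ge I$ entrywise, we have $\frac12\mathbf 1\le w\le\frac32\kappa\mathbf 1$. With $\alpha=1/(3\kappa)$, it follows that
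$$P^\top w\le w-\tfrac12\mathbf 1\le(1-\alpha)w .$$

Let $\Lambda=\operatorname{diag}(w)$. Then $W=(1-\alpha)^{-1}\Lambda P\Lambda^{-1}$ is nonnegative with column sums at most one, and $Q_\alpha=\Lambda M\Lambda^{-1}$. A vector $x$ solves the given problem exactly when $\Lambda x$ solves (1) with right-hand side $\Lambda b$.

Apply Theorem 2 with accuracy $\varepsilon/(9\kappa^2)$, noting that $N\le2E$. After undoing the scaling, the $\ell_1$-error is at most
$$2\cdot3\kappa\cdot\frac{\varepsilon}{9\kappa^2}\cdot\frac{3\kappa}2\,\|b_+\|_1=\varepsilon\|b_+\|_1 .\qquad\square$$
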